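\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cb}{\overline{\mathbb C}_+}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ep}{\varepsilon}
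\newcommand{\jx}{\langle x\rangle}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Prescribed spectrum and large time growth]{Prescribed spectrum and large time growth for the Schr\"odinger equation with complex-valued potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all possible spectra of $H=-\Delta+V$ in dimension three, for complex potentials $V=O(|x|^{-\rho})$ with $\rho>2$. A Blaschke condition and a Carleson condition characterize the eigenvalues, with their multiplicities, together with the real resonances. This follows from a universality theorem: up to a zero-free factor, every function in a natural algebra is the perturbation determinant of a Schwartz potential. In particular, eigenvalues can accumulate at the threshold zero, even along the negative axis. When the spectrum is real, $e^{-itH}$ grows at most like $e^{C\sqrt t}$, and this rate is attained.
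\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Schr\"odinger equation
\begin{equation}
i\partial_tu=Hu,\qquad u(0)=u_0\in L^2(\R^3),
\end{equation}
where $H=-\Delta+V$ and the complex-valued potential $V$ satisfies
\begin{equation}\label{decay}
|V(x)|\le C\jx^{-\rho}\quad\text{for some }\rho>2 .
\end{equation}
Such potentials describe absorption and gain, for instance in the optical model of nuclear scattering. We ask which spectra $H$ can have, and how fast solutions can grow when no eigenvalue forces them to.

For real $V$ the picture is classical. There are finitely many eigenvalues and no positive resonances, and the resolvent at zero energy is no more singular than $z^{-1}$. Jensen and Kato \cite{JK} derived from this the large-time expansion of $e^{-itH}$. Aafarani \cite{Aa} extended their theory to complex $V$ under three hypotheses, called (H1)--(H3) there. These require finitely many outgoing positive resonances, and the non-degeneracy of certain bilinear forms on the resonant states and on the zero eigenspace. It is pointed out in \cite{Aa} that the status of the condition on positive resonances is unclear in general. Assumptions of finiteness, or of finite order, also underlie \cite{Go,Wa2,FF,BFN}.

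Much less is known without such assumptions. Pavlov \cite{Pa} proved that there are finitely many eigenvalues if $V=O(e^{-c|x|^{1/2}})$, on the half-line and in $\R^3$; see \cite{FLS,BFV} for quantitative results in this direction. On the half-line with a complex boundary condition, he also constructed eigenvalues accumulating at a positive energy, and he studied the set of accumulation points. B\"ogli \cite{Bo} found potentials in $L^p(\R^3)$, $p>3$, whose eigenvalues accumulate everywhere on $[0,\infty)$, with no control on the rate of decay. In dimension one, Konotop and Zezyulin \cite{KZ} produced two or three prescribed real resonances and asked for an arbitrary number. Eigenvalues do not accumulate at a regular threshold, and the case of a singular threshold is left open in \cite[Section 3]{Wa1}. In the opposite direction, eigenvalues are zeros of an analytic determinant, so function theory gives necessary conditions on them (see \cite{FS}).

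We show that function theory is the only constraint. Up to a zero-free factor, the determinants of Schwartz potentials are exactly the functions $1+\int_0^\infty f(t)e^{ikt}dt$ with $f$ rapidly decaying (Theorem \ref{thm:det}). This gives a necessary and sufficient condition for a set to consist of precisely the eigenvalues and real resonances of some $H$ (Theorem \ref{thm:spec}). It follows that a Schwartz potential can have infinitely many negative eigenvalues, and real resonances of any order (Corollary \ref{cor}). For the evolution, we find the optimal growth bound $e^{C\sqrt t}$ in the absence of unstable eigenvalues (Theorem \ref{thm:time}).

The main step is to construct a potential whose determinant has a zero of order at least six at the threshold, and no other zero. When this potential is contracted to a point, it scatters waves of bounded frequency like a dipole of very large strength. A tiny perturbation placed around it then changes the determinant by an amount of order one, and does so almost linearly. The inverse problem thereby becomes a small perturbation of an explicit linear one. We use Christiansen's observation \cite{Ch} that potentials with only positive angular frequencies leave the determinant unchanged; see also Autin \cite{Au}. We also use a multiplier identity in the style of \cite{FKV}, and we measure functions of the spectral parameter in a Wiener algebra, as in \cite{BG}.

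Section \ref{sec:res} contains the statements. The degenerate potential is built in Section \ref{sec:core}, and its perturbations are analyzed in Section \ref{sec:red}. Theorem \ref{thm:det} is proved in Section \ref{sec:inv}, Theorem \ref{thm:spec} and Corollary \ref{cor} in Section \ref{sec:spec}, and Theorem \ref{thm:time} in Section \ref{sec:time}.

\medskip
\paragraph{\textbf{Notation}}
We write $\C_+=\{\Im k>0\}$, $\jx=(1+|x|^2)^{1/2}$, $L^{2,s}=\jx^{-s}L^2(\R^3)$ and $\|A\|_{(s)}=\|\jx^{-s}A\jx^{-s}\|_{L^2\to L^2}$. The pairing $(f,g)=\int fg$ is bilinear, and $f\otimes g$ is the operator $u\mapsto(g,u)f$. Points of $\R^3$ are written $x=r\omega$ with $\omega\in\Sp$. We put $\zeta=x_1+ix_2$ and denote the open unit ball by $B$. The Laplace transform of a function or measure $m$ on $[0,\infty)$ is $\widehat m(k)=\int e^{ikt}\,m(dt)$.

\section{Assumptions and statement of the main results}\label{sec:res}

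\subsection{The operator}
We use the spectral parameter $z=k^2$, $k\in\Cb$. The free resolvent $R_0(k)$ is convolution with $G_k(x)=e^{ik|x|}/(4\pi|x|)$, and $R(k)=(H-k^2)^{-1}$. Fix $1<s\le\rho/2$ and let $K(k)=R_0(k)V$ act on $L^{2,-s}$. In the Hilbert--Schmidt norm, $K$ is holomorphic on $\C_+$, and bounded and H\"older continuous on $\Cb$. Moreover $\|K(k)\|=O(|k|^{-1})$ (see \cite{JK}). Hence the regularized determinant
\[
D_V(k)={\det}_2(I+K(k))
\]
is holomorphic on $\C_+$, and bounded and H\"older continuous on $\Cb$. It tends to $1$ at infinity, since $\tr K(k)^2\to0$ by the Riemann--Lebesgue lemma. It does not depend on $s$, and it is also the determinant of the transpose $I+VR_0(k)$ on $L^{2,s}$.

Let $Z(V)$ be the set of zeros of $D_V$ in $\Cb$. A point $k\in\C_+$ is a zero of order $n$ exactly when $k^2$ is an eigenvalue of algebraic multiplicity $n$ \cite[Section 3]{FLS}. In the terminology of \cite{Aa}, a real zero $k$ is an outgoing positive resonance $k^2$ if $k>0$, an incoming one if $k<0$, and a zero eigenvalue or zero resonance if $k=0$.

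From $R=(I+K)^{-1}R_0$, from $(I+K)^{-1}=I-RV$, and from Carleman's inequality \cite[XI.6.27]{DS}, we have
\begin{equation}\label{carleman}
1+\|R(k)\|_{(s)}\asymp\|(I+K(k))^{-1}\|\le C|D_V(k)|^{-1}.
\end{equation}
We shall also use that, if $A$ is Hilbert--Schmidt and $I+A$ is invertible,
\begin{equation}\label{rankone}
{\det}_2(I+A+f\otimes g)={\det}_2(I+A)\,\big(1+(g,(I+A)^{-1}f)\big)\,e^{-(g,f)}.
\end{equation}

\subsection{Admissible functions and sets}

\begin{defi}
The class $\cF$ consists of the functions $F=1+\widehat f$ on $\Cb$ with $\int_0^\infty(1+t)^n|f(t)|\,dt<\infty$ for every $n$.
\end{defi}

By the Paley--Wiener theorem we have the following criterion:
\begin{equation}\label{PW}
F\in H^\infty(\C_+)\cap C(\Cb)\ \text{ and }\ (F-1)^{(j)}\in L^2(\R)\text{ for all }j\ge0\quad\Longrightarrow\quad F\in\cF.
\end{equation}

\begin{defi}
Let $(k_j)$ be a finite or infinite sequence in $\C_+$, with repetitions allowed, and let $E\subset\R$. Put $Z=\{k_j\}\cup E$. The pair $((k_j),E)$ is \emph{admissible} if $Z$ is compact and
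\begin{equation}\label{adm}
\sum_j\Im k_j<\infty,\qquad\int_{-T}^T\log\dist(t,Z)\,dt>-\infty\quad\text{for all }T>0 .
\end{equation}
\end{defi}

\subsection{Main results}

\begin{thm}\label{thm:det}
For every $F=1+\widehat f\in\cF$ there is a potential $V\in\cS(\R^3)$ with the following properties.
\begin{enumerate}
\item[(a)] $D_V=FU$, where $U$ is holomorphic on $\C_+$, continuous and zero-free on $\Cb$, and tends to $1$ at infinity.
\item[(b)] $\dim\Ker(I+K(k))\le1$ for all $k\in\Cb$, and for every $s>1$
\[
1+\|R(k)\|_{(s)}\asymp|F(k)|^{-1},\qquad k\in\Cb\setminus Z(V).
\]
\end{enumerate}
If $\int e^{ct^\alpha}|f(t)|\,dt<\infty$ for some $c>0$ and $0<\alpha<1$, then $V$ can be chosen so that it and all its derivatives are $O(e^{-c|x|^\alpha})$.

Conversely, $D_V\in\cF$ for every $V\in\cS(\R^3)$.
\end{thm}

The next theorem prescribes the whole spectrum: the operator obtained has no other eigenvalue and no other real resonance.

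\begin{thm}\label{thm:spec}
For a sequence $(k_j)$ in $\C_+$ and a set $E\subset\R$, the following are equivalent.
\begin{enumerate}
\item[(i)] There is $V$ satisfying \eqref{decay} such that the discrete eigenvalues of $H$, repeated according to algebraic multiplicity, are the numbers $k_j^2$, and $Z(V)\cap\R=E$.
\item[(ii)] There is such a $V$ in $\cS(\R^3)$.
\item[(iii)] The pair $((k_j),E)$ is admissible.
\end{enumerate}
\end{thm}

Thus decay faster than every power gives no more information on the spectrum than decay like $|x|^{-2-\epsilon}$. For example, the positive resonances can form a Cantor set of Hausdorff dimension one while there is no eigenvalue: take $2^n$ intervals of length $2^{-n}n^{-3}$ at the $n$-th stage.

\begin{cor}\label{cor}
\begin{enumerate}
\item[(a)] A sequence of negative numbers $\lambda_j$ is the sequence of discrete eigenvalues of a Schwartz potential if and only if $\sum|\lambda_j|^{1/2}<\infty$.
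\item[(b)] For each $\alpha<1/2$ there is a smooth $V=O(e^{-|x|^\alpha})$ whose discrete spectrum is an infinite sequence of negative numbers tending to zero.
\item[(c)] For each $k_0\in\R$ and $n\ge1$ there is $V\in\cS(\R^3)$ with $Z(V)=\{k_0\}$, $\dim\Ker(I+K(k_0))=1$ and $\|R(k)\|_{(s)}\asymp|k-k_0|^{-n}$ near $k_0$.
\end{enumerate}
\end{cor}

By Pavlov's theorem, (b) is false for $\alpha=1/2$. Parts (a) and (b) rule out any bound of Cwikel--Lieb--Rozenblum type for complex potentials, even one that counts only negative eigenvalues. (Counterexamples to a Birman--Schwinger counting bound, for operators that are not of Schr\"odinger type, are given in \cite{BP}.) Part (c) shows that the hypotheses of \cite{Aa} cannot be removed: the expansions proved there allow only $n\le2$ when $k_0=0$, and only $n=1$ when $k_0>0$.

Our last result needs no hypothesis on the real resonances or on the threshold.

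\begin{thm}\label{thm:time}
\begin{enumerate}
\item[(a)] If $V$ satisfies \eqref{decay} and $H$ has no eigenvalue with positive imaginary part, then $\|e^{-itH}\|\le Ce^{C\sqrt t}$ for $t\ge0$.
\item[(b)] For each $0<\alpha\le1/2$ there is $V\in\cS(\R^3)$ with $\sigma(H)=[0,\infty)$ and $Z(V)=\{1\}$ such that
\[
c\,e^{ct^\alpha}\le\|e^{-itH}\|\le Ce^{Ct^\alpha},\qquad t\ge0,
\]
with $c,C>0$. A lower bound of the same form holds for $\sup_{0\le t'\le t}\|e^{-it'H}\|_{(s)}$, for every $s>1$.
\end{enumerate}
\end{thm}

\section{A degenerate singularity at zero energy}\label{sec:core}

This section is devoted to the following statement.

\begin{prop}\label{prop:core}
There is an even function $W\in C_c^\infty(B)$ such that:
\begin{enumerate}
\item[(a)] the entire function $D_W$ has no zero in $\Cb\setminus\{0\}$, and has a zero of order $N\ge6$ at $0$;
\item[(b)] $\Ker(I+R_0(0)W)$ is spanned by one odd function $u$, and $\int(x\cdot y)W(y)u(y)\,dy$ is a nonzero multiple of $\zeta$.
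\end{enumerate}
\end{prop}

\subsection{A radial potential}
We first look for a zero eigenvalue of angular momentum one, with no other eigenvalue. A real potential cannot achieve this, because the radial ground state would lie below it.

Let $t=\log r$, with a dot denoting $d/dt$. Let $Q$ be smooth and constant near $\pm\infty$, and consider
\begin{equation}\label{radial}
-u''+\big(Q(\log r)-\tfrac14\big)r^{-2}u=k^2u,\qquad r>0,\quad k\in\Cb .
\end{equation}
Call a nonzero solution a \emph{mode} if $u=O(r)$ and $u'=O(1)$ as $r\to0$, and $e^{-ikr}u$ is a polynomial in $1/r$ for large $r$.

\begin{lem}\label{lem:mult}
If $\Re(Q-\dot Q)>(\Im Q)^2$ on $\R$, then \eqref{radial} has no mode.
\end{lem}

\begin{proof}
Let $u$ be a mode and $\psi(t)=r^{-1/2}e^{-ikr}u(r)$. Then $\psi$ and $\dot\psi$ are $O(e^{-|t|/2})$, we have $\dot\psi+\psi/2=O(e^{-3t/2})$ as $t\to+\infty$, and
\[
-\ddot\psi+Q\psi=2ike^t(\dot\psi+\psi/2).
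\]
Multiply by the conjugate of $2\dot\psi+\psi$, integrate and take real parts:
\[
\int\Big(|\dot\psi|^2+\Re(Q-\dot Q)|\psi|^2-2\Im Q\,\Im(\psi\overline{\dot\psi})\Big)dt=-4\Im k\int e^t|\dot\psi+\psi/2|^2dt\le0 .
\]
The integrand on the left is at least $(\Re(Q-\dot Q)-(\Im Q)^2)|\psi|^2$. Hence $\psi=0$.
\end{proof}

Fix a smooth odd function $a:\R\to\C$ with $a(\tau)=-\tau$ for $|\tau|\le5/4$, with $a(\tau)=3/2$ for $\tau\le-2$, and with
\[
\tfrac54\le\Re a\le\tfrac32,\qquad0\le\Im a\le\tfrac1{10},\qquad a\ne\sqrt2\qquad\text{for }\tau\le-\tfrac54 .
\]
For $\delta>0$ put
\[
p(t)=a(\delta t),\qquad q=\dot p+p^2-\tfrac94,\qquad W_0(x)=r^{-2}q(\log r).
\]
Then $W_0\in C_c^\infty(\R^3)$.

\begin{lem}\label{lem:radial}
For small $\delta$, $I+R_0(k)W_0$ is injective for $k\in\Cb\setminus\{0\}$. For $k=0$ its kernel is spanned by $x_jg(r)$, $j=1,2,3$, where $g$ is smooth, has no zeros, and is a multiple of $r^{-3}$ for large $r$.
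\end{lem}

\begin{proof}
Each nonzero spherical harmonic component of an element of the kernel gives a mode of \eqref{radial} with $Q=(\ell+\frac12)^2+q$, where $\ell$ is the degree.

\smallskip\noindent\emph{The case $\ell\ge2$.} Here $\Re(Q-\dot Q)\ge3$ and $|\Im Q|\le1$ for small $\delta$, uniformly in $\ell$. So Lemma \ref{lem:mult} applies.

\smallskip\noindent\emph{The case $\ell=1$.} For $k=0$ the solution that is regular at the origin is $u_1=\exp\int(p+\frac12)dt$. It is a multiple of $1/r$ for large $r$, and we put $g=u_1/r^2$.

Suppose that $u$ is a mode for some $k\ne0$. Its Darboux transform $u'-(p+\frac12)u/r$ is nonzero, since $u$ is not a multiple of $u_1$. It is then a mode of \eqref{radial} with $Q$ replaced by $\wt Q=(p+1)^2-\dot p$. For $|\delta t|\le5/4$ the function $\wt Q$ is real, and
\[
\wt Q-\dot{\wt Q}=(p+1+\delta)^2+\delta-\delta^2>0 .
\]
Elsewhere $p+1=X+iX'$ with $|X|\ge1/4$ and $|X'|\le1/10$, so
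\[
\Re(\wt Q-\dot{\wt Q})-(\Im\wt Q)^2=X^2-X'^2-4X^2X'^2+O(\delta)\ge\tfrac1{20}-O(\delta).
\]
This contradicts Lemma \ref{lem:mult}.

\smallskip\noindent\emph{The case $\ell=0$.} The function $a^2-2$ takes its values in $\Cb\setminus\{0\}$. It therefore has a smooth square root $\nu$ with $\Re\nu\ge0$ and $\nu(\tau)=1/2$ for $|\tau|\ge2$. We have $Q(t)=(\nu^2+\delta a')(\delta t)$. Let $y$ solve $\dot y+y^2=Q$, with $y=1/2$ for $t\le-2/\delta$. We claim that $y$ exists on $\R$ and that
\begin{equation}\label{wkb}
y(t)=\nu(\delta t)+O(\delta)\ \text{ uniformly},\qquad y(+\infty)=\tfrac12 .
\end{equation}
Put $\nu_1=(a'-\nu')/(2\nu)$, $\nu_2=-(\nu_1'+\nu_1^2)/(2\nu)$ and $y_*(t)=(\nu+\delta\nu_1+\delta^2\nu_2)(\delta t)$. The difference $\eta=y-y_*$ satisfies
\[
\dot\eta=-(2y_*+\eta)\eta+O(\delta^3),
\]
where the last term is supported in $|t|\le2/\delta$. As long as $|\eta|\le\delta$ we have $\Re(2y_*+\eta)\ge-C\delta$. So Gronwall's lemma gives $\eta=O(\delta^2)$ on $|t|\le2/\delta$. Afterwards $\dot\eta=-(1+\eta)\eta$, and \eqref{wkb} follows. In particular the regular solution for $k=0$, namely $\exp\int(y+\frac12)dt$, is unbounded and is not a mode.

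Suppose now that there are modes for sequences $\delta_j\to0$ and $k_j\ne0$. A dilation of $r$ translates $t$ and allows us to assume $|k_j|=1$. Along a subsequence, $k_j\to k$, and the translated functions $y_j$, $Q_j$ converge boundedly and locally uniformly to constants $\nu_*$, $\nu_*^2$ with $\Re\nu_*\ge0$. The function $u_j=\exp\int_0^{\log r}(y_j+\frac12)dt$ has nondecreasing modulus. The $j$-th mode is proportional both to $u_jh_j$ and to $e^{ik_jr}m_j$, where
\begin{align*}
h_j(r)&=1-k_j^2\int_0^r\!\!\int_0^{r'}\frac{u_j(r'')^2}{u_j(r')^2}\,h_j(r'')\,dr''dr',\\
m_j(r)&=1+\int_r^\infty\frac{e^{2ik_j(r'-r)}-1}{2ik_j}\,\frac{Q_j(\log r')-\frac14}{r'^2}\,m_j(r')\,dr'.
\end{align*}
By dominated convergence in these Volterra equations, $u_jh_j$ and $e^{ik_jr}m_j$ converge in $C^1_{\rm loc}(0,\infty)$. The limits are nonzero multiples of $\sqrt rJ_{\nu_*}(kr)$ and $\sqrt rH^{(1)}_{\nu_*}(kr)$. Their Wronskian is not zero, which is a contradiction.
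\end{proof}

\subsection{Lowering the geometric multiplicity}

\begin{proof}[Proof of Proposition \ref{prop:core}]
After a dilation we may assume that $W_0$ is supported in $B$. Let $M(k)=I+R_0(k)W_0$ on $L^2(B)$, and let $P$ be the orthogonal projection onto $\Ker M(0)$. For $\psi\in\Ker M(0)$ we have $\int W_0\psi=0$, so $M(k)\psi=O(k^2)$. Thus
\[
M(k)=\big(M(k)(I-P)+k^{-2}M(k)P\big)(I-P+k^2P),
\]
and the first factor is entire. Since $P$ has rank three, $D_{W_0}$ vanishes at $0$ to order at least six. By Lemma \ref{lem:radial}, $W_0$ satisfies (a).

Let $0\le\theta\in C_c^\infty(0,1)$ be nonzero, and put
\[
W_+=\theta(r)\,\overline{g(r)}^{\,2}\,\zeta x_3,\qquad W=W_0+\eta W_+ .
\]
The function $W$ is even. Rotation about the $x_3$-axis multiplies $\eta$ by an arbitrary phase and does not change $D_W$. As $D_W(k)$ is entire in $\eta$, it is constant in $\eta$; this is the argument of \cite{Ch}. So $D_W=D_{W_0}$ and (a) holds.

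Let $u\in\Ker(I+R_0(0)W)$, and let $u_m$ be its component of frequency $m$ in the angle $\arg\zeta$. Then
\begin{equation}\label{chain}
M(0)u_m=-\eta R_0(0)W_+u_{m-1}.
\end{equation}
The kernel of $M(0)$ is spanned by $\bar\zeta g$, $x_3g$ and $\zeta g$, which have frequencies $-1,0,1$. So $M(0)$ is invertible on the sum of the frequencies $|m|\ge2$. Fix $\eta\ne0$ so small that \eqref{chain} gives $\|u_m\|\le\frac12\|u_{m-1}\|$ for $|m|\ge2$. Since the norms $\|u_m\|$ are bounded, $u_m=0$ for $m\le-2$. Hence $u_{-1}$ is a multiple of $\bar\zeta g$.

Pairing \eqref{chain} with $W_0\psi$ gives $(\psi,W_+u_{m-1})=0$ for all $\psi\in\Ker M(0)$. But
\[
(x_3g,W_+\bar\zeta g)=\int\theta|g|^4|\zeta|^2x_3^2\,dx>0 .
\]
Taking $\psi=x_3g$ we get $u_{-1}=0$, so $u_0$ is a multiple of $x_3g$. Taking $\psi=\bar\zeta g$ we get $u_0=0$. Therefore $u_1$ is a multiple of $\zeta g$, and it determines $u$.

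The kernel is nontrivial because $D_W(0)=0$. So it is spanned by one function $u$ with $u_1=\zeta g$. This function is odd, since $W$ is even and $u_1$ is odd. Finally,
\[
u(x)=-\frac1{4\pi r^3}\int(x\cdot y)W(y)u(y)\,dy+O(r^{-3}),
\]
and comparing the frequencies $-1,0,1$ gives (b).
\end{proof}

\section{Reduction to a scalar function}\label{sec:red}

\subsection{A rank one regularization}
Fix $W$, $N$ and $u$ as in Proposition \ref{prop:core}. We denote the spectral parameter of $W$ by $\kappa$.

\begin{lem}\label{lem:reg}
There are an odd $\xi\in C_c^\infty(B)$, a rational function $c(\kappa)$ and $\gamma>0$ such that $\wt W(\kappa)=W+c(\kappa)\,\xi\otimes\xi$ has the following properties.
\begin{enumerate}
\item[(a)] $I+\wt WR_0$ is invertible for all $\kappa\in\Cb$. The operator $\wt R=R_0(I+\wt WR_0)^{-1}$ satisfies $1-c\,(\xi,\wt R\xi)=\kappa^N/\Theta(\kappa)$, where $\Theta$ is holomorphic and zero-free near $\Cb$.
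\item[(b)] Put $\sigma=c\,\Theta$, $\varphi_\kappa=(I+\wt WR_0)^{-1}\xi$ and $T=(I+\wt WR_0)^{-1}\wt W$. Then $\sigma(\kappa)$, $\varphi_\kappa(y)\,dy$ and the kernel $T(\kappa;y,y')\,dy\,dy'$ are the Laplace transforms in $t$ of measures on $\R_+$, $\R_+\times B$ and $\R_+\times B^2$. The function $e^{\gamma t}$ is integrable against their total variations.
\item[(c)] $\sigma(0)\ne0$, $\varphi_\kappa$ is odd, and $\int(x\cdot y)\varphi_0(y)\,dy=p_0\zeta$ with $p_0\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
We work on $L^2(B)$. There, for $\Im\kappa\ge-1$, $R_0(\kappa)$ has bounded Hilbert--Schmidt norm, and its operator norm is $O(\langle\kappa\rangle^{-1})$ \cite[Theorem 3.1]{DZ}.

Choose an odd $\xi$ with $(\xi,u)\ne0$. The operator $I+(W+\xi\otimes\xi)R_0(0)$ is injective. Indeed, if it annihilates $f$, pairing with $u$ gives $(\xi,R_0(0)f)=0$. Then $R_0(0)f$ is a multiple of $u$, so it vanishes, and so does $f$. By \eqref{rankone}, the function
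\[
\beta(\kappa)=\kappa^N\big(\xi,R_0(I+WR_0)^{-1}\xi\big)
\]
is therefore holomorphic near $\Cb$, with $\beta(0)\ne0$. It is $O(\langle\kappa\rangle^{N})$. Normalize $\xi$ so that $\beta(0)=1$, and for $\delta>0$ put
\[
c(\kappa)=\frac{(\kappa+i\delta)^N-\kappa^N}{(1-i\kappa)^{2N}},\qquad\Theta=\kappa^N+c\beta .
\]
On $\Cb$ we have
\[
|\Theta-(\kappa+i\delta)^N|=|(\kappa+i\delta)^N-\kappa^N|\,\Big|\frac{\beta(\kappa)}{(1-i\kappa)^{2N}}-1\Big|\le N\delta|\kappa+i\delta|^{N-1}\cdot C|\kappa| .
\]
Fix $\delta$ so small that this is at most $\frac12|\kappa+i\delta|^N$. Then $\Theta$ has no zero in $\Cb$. By \eqref{rankone},
\[
{\det}_2(I+\wt WR_0)=\kappa^{-N}D_W\,\Theta\,e^{-c(\xi,R_0\xi)}\ne0 .
\]
The resolvent identity gives $1-c(\xi,\wt R\xi)=(1+c\beta\kappa^{-N})^{-1}$. This proves (a).

For some $\gamma>0$, the function $\beta$ is holomorphic, and $(I+\wt WR_0)^{-1}$ is holomorphic and bounded, on $\Im\kappa\ge-2\gamma$. Note that $T=\wt W-\wt WR_0\wt W+\wt WR_0TR_0\wt W$. Hence
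\[
\sigma,\qquad\varphi_\kappa-\xi,\qquad T-W+WR_0W
\]
are $O(\langle\kappa\rangle^{-1})$ on this half-plane, in $\C$, $L^2(B)$ and $L^2(B^2)$ respectively. By the Paley--Wiener theorem they are Laplace transforms of functions in $e^{-2\gamma t}L^2\subset e^{-\gamma t}L^1$. The terms $\xi$, $W$ and $WR_0W$ are Laplace transforms of finite measures with compact support. This proves (b).

Finally, $\sigma(0)=(i\delta)^{2N}$, and $\wt W$ commutes with $x\mapsto-x$. Also $(I+\wt W(0)R_0(0))Wu=-c(0)(\xi,u)\xi$. So $\varphi_0$ is a nonzero multiple of $Wu$, and (c) follows.
\end{proof}

\subsection{Contraction to a point}
For $0<\ep\le1/2$ let $W_\ep=\ep^{-2}W(\cdot/\ep)$, $\xi_\ep=\ep^{-5/2}\xi(\cdot/\ep)$ and $\wt W_\ep=W_\ep+c(\ep k)\,\xi_\ep\otimes\xi_\ep$. Put $\wt R_\ep=R_0(k)(I+\wt W_\ep R_0(k))^{-1}$. By scaling, $(\xi_\ep,\wt R_\ep\xi_\ep)$ is the value of $(\xi,\wt R\xi)$ at $\kappa=\ep k$. Moreover $\wt R_\ep\xi_\ep=\ep^{3/2}\phi$, and $\wt R_\ep$ has the symmetric kernel $\cG$, where
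\begin{align}
\phi(x)&=\ep^{-1}\int G_k(x-\ep y)\,\varphi_{\ep k}(y)\,dy,\label{phi}\\
\cG(x,x')&=G_k(x-x')-\ep\iint G_k(x-\ep y)\,T(\ep k;y,y')\,G_k(x'-\ep y')\,dy\,dy'.\label{G}
\end{align}
For $|x|,|x'|\ge1$ and $y\in B$ we have
\begin{equation}\label{elem}
|x-\ep y|\ge|x|/2,\qquad|x-x'|\le2|x||x'| .
\end{equation}
Hence $|\cG(x,x')|\le C/|x-x'|$ there, uniformly in $k$ and $\ep$.

\begin{lem}\label{lem:scalar}
There is $c_1>0$, independent of $\ep$, with the following property. Let $v\in\cS(\R^3)$ vanish on $B$ and satisfy $\int r\sup_\omega|v(r\omega)|\,dr\le c_1$. Put $V=W_\ep+v$. Then $\dim\Ker(I+K(k))\le1$ on $\Cb$, and $D_V$ is the product of
\begin{equation}\label{E}
\cE(k)=k^N+\ep^{3-N}\sigma(\ep k)\sum_{n\ge1}(-1)^{n-1}\big(\phi,v(\cG v)^{n-1}\phi\big)
\end{equation}
with a function that is holomorphic on $\C_+$, and continuous and zero-free on $\Cb$.
\end{lem}

\begin{proof}
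Recall Newton's formula
\begin{equation}\label{newton}
\int_{\Sp}\frac{d\omega}{|r\omega-x'|}=\frac{4\pi}{\max(r,|x'|)} .
\end{equation}
It shows that $v\wt R_\ep$ has norm at most $1/2$ on $L^1(\{|x|\ge1\})$ if $c_1$ is small. So the Fredholm operator $I+v\wt R_\ep$ is invertible on $L^{2,2}\subset L^1$. Now
\[
I+VR_0=(I+v\wt R_\ep)(I+\wt W_\ep R_0)-c(\ep k)\,\xi_\ep\otimes R_0\xi_\ep
\]
is a rank one perturbation of an invertible operator. This gives the bound on the kernel. By \eqref{rankone}, $D_V$ is a zero-free factor times
\[
1-c(\ep k)\big(\xi_\ep,\wt R_\ep(I+v\wt R_\ep)^{-1}\xi_\ep\big).
\]
By the Neumann series and Lemma \ref{lem:reg}(a), this equals $\ep^N\cE(k)/\Theta(\ep k)$.
\end{proof}

\subsection{Function spaces}
A \emph{weight} is a continuous nondecreasing function $w$ on $[0,\infty)$, with $w(0)=1$, such that:
\begin{enumerate}
\item[(w1)] $w(a+b)\le w(a)w(b)$, and $w(t)=O(e^{\gamma' t})$ for every $\gamma'>0$;
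\item[(w2)] $(1+b)^3w(a+b)\le Cw(a)w(b)$ for $0\le b\le a$;
\item[(w3)] $t^{-n}w(t)$ is eventually increasing, for every $n$.
\end{enumerate}
The function $e^{ct^\alpha}$, $0<\alpha<1$, is a weight, because $(a+b)^\alpha\le a^\alpha+\alpha b^\alpha$ for $b\le a$. So is $\prod_n(1+t/T_n)$ when $T_1\ge2$ and $T_{n+1}\ge2T_n$, because in that case $w(a+b)\le e^2(1+b)w(a)$ for $b\le a$. Choosing the $T_n$ large, one after the other, we see that for each $1+\widehat f\in\cF$ there is a weight with
\begin{equation}\label{weight}
\int(1+t)^2w(t)|f(t)|\,dt<\infty .
\end{equation}

Fix a weight and put $w_j=(1+t)^jw$. Let $\cA_j$ be the Banach algebra of Laplace transforms of measures on $[0,\infty)$, with norm $\|\widehat m\|_j=\int w_j\,d|m|$. It contains the constants and $1/(k+i)$. Define
\begin{align*}
\cY&=\{a_0+a_1k+k^2g:\ a_0,a_1\in\C,\ g\in\cA_0\},&&\text{with norm }|a_0|+|a_1|+\|g\|_0,\\
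\cX&=L^1([1,\infty),w(2r)\,dr).
\end{align*}
From the identities
\begin{equation}\label{taylor}
e^{ik\tau}=1+ik\int_0^\tau e^{ikt}dt=1+ik\tau-k^2\int_0^\tau(\tau-t)e^{ikt}dt
\end{equation}
we obtain, for $j=0,1,2$ and $k\in\Cb$,
\begin{equation}\label{Y}
\|k^jg\|_\cY\le C\|g\|_{2-j},\qquad\|ge\|_\cY\le C\|g\|_2\|e\|_\cY,\qquad|e(k)|\le C|k+i|^2\|e\|_\cY .
\end{equation}
The linear map $\pi e=(e'(0),e^{(4)}(0))$ is bounded from $\cY$ to $\C^2$.

Let $\cJ_j$ be the set of Laplace transforms of functions in $C^\infty(\R)$ that vanish for $t\le2$ and have all derivatives in $L^1(w_j\,dt)$. These derivatives are then $O(1/w_j)$. The set $\cJ_j$ is stable under multiplication by $k$ and by $\cA_j$. Also $\cJ_2\cY\subset\cJ_0\cap\cY$.

\subsection{Expansion of the scalar function}
Put
\[
\phi_*(x)=\zeta r^{-3}(1-ikr)e^{ikr},\qquad c_0=\frac{\sigma(0)p_0^2}{(4\pi)^2},\qquad h=\frac{\ep^{N-3}}{c_0}.
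\]
Let $Y(\omega)$ be the multiple of $(\omega_1-i\omega_2)^2$ with $\int_{\Sp}Y(\omega)(\omega_1+i\omega_2)^2d\omega=1$. It is even, and it is orthogonal to the polynomials of degree at most one.

Let $\varrho_1,\varrho_2$ be even test functions supported in $\{|x|>1,\ \zeta\ne0\}$. They will be fixed in Lemma \ref{lem:quad}. For $\mu\in\C^2$ put $\varrho_\mu=\mu_1\varrho_1+\mu_2\varrho_2$, and let $v_\mu=r^3\varrho_\mu/\zeta$, which is odd. We take
\begin{equation}\label{v}
v=h\,b(r)Y(\omega)+h^{1/2}v_\mu,\qquad b\in\cX,
\end{equation}
with $b=0$ for $r<1$, and we define
\begin{align*}
Lb&=\int b\,Y\phi_*^2\,dx=\int_1^\infty b(r)\,r^{-2}(1-ikr)^2e^{2ikr}dr,\\
\cQ_\mu&=(v_\mu\phi_*,R_0v_\mu\phi_*)=\iint\varrho_\mu(x)\varrho_\mu(x')(1-ikr)(1-ikr')\frac{e^{ik(r+r'+|x-x'|)}}{4\pi|x-x'|}\,dx\,dx'.
\end{align*}

\begin{prop}\label{prop:exp}
Let $M>0$. For $\ep$ small, $\|b\|_\cX\le M$ and $|\mu|\le M$, the function \eqref{E} associated with \eqref{v} has the form
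\[
\cE=k^N+Lb-\cQ_\mu+(k+i)\,e(b,\mu).
\]
Here $e$ takes values in $\cY$, and its norm and its Lipschitz constant in $(b,\mu)$ are at most $C_M\ep$.
\end{prop}

Since $\phi_*^2$ decays only like $r^{-4}$ at $k=0$, inverting $L$ costs two powers of $r$. The norm of $\cY$ accounts for this loss. The next lemma recovers the two powers in the error terms.

\begin{lem}\label{lem:ang}
Let $r\ge1$, $s_1\ge0$, $P,P'\in\R^3$ and $\lambda=s_1+|P|+|P'|$. Then
\begin{multline*}
\Big\|e^{iks_1}\int_{\Sp}Y(\omega)G_k(r\omega-P)G_k(r\omega-P')\,d\omega\Big\|_\cY\\
\le C(1+\lambda)^2w(2r+\lambda)\int_{\Sp}\frac{d\omega}{|r\omega-P||r\omega-P'|}.
\end{multline*}
\end{lem}

\begin{proof}
Put $A(\omega)=(|r\omega-P||r\omega-P'|)^{-1}$ and $\tau(\omega)=s_1+|r\omega-P|+|r\omega-P'|$, so that $|\tau-2r|\le\lambda$. We must estimate $\int YAe^{ik\tau}d\omega$. If $r\le4(1+\lambda)$, the bound $\|e^{ik\tau}\|_\cY\le Cw_2(\tau)$ suffices. Otherwise $A\asymp r^{-2}$, and
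\[
A=r^{-2}+r^{-3}\omega\cdot(P+P')+O(\lambda^2r^{-4}),\qquad\tau=s_1+2r-\omega\cdot(P+P')+O(\lambda^2r^{-1}).
\]
By the orthogonality property of $Y$,
\[
I_0=\int YA\,d\omega=O(\lambda^2r^{-4}),\qquad I_1=\int YA\tau\,d\omega=O(\lambda^2r^{-3}).
\]
By \eqref{taylor}, our function is $I_0+ikI_1-k^2\widehat m$, where $m(t)=\int YA\,(\tau-t)_+\,d\omega$. For $t\le2r-\lambda$ we have $m=I_1-tI_0=O(\lambda^2r^{-3})$. For $|t-2r|\le\lambda$ we have $m=O(\lambda r^{-2})$, and $m=0$ for larger $t$. Hence $\int|m|w\,dt\le C\lambda^2r^{-2}w(2r+\lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
Insert \eqref{v} into \eqref{E}. The function $\phi$ is odd and $\cG(-x,-x')=\cG(x,x')$. So the terms with an odd number of factors $v_\mu$ vanish. A term with $l$ factors $bY$ and $2m$ factors $v_\mu$ carries the coefficient $\pm c_0^{-1}\sigma(\ep k)h^{l+m-1}$. By Lemma \ref{lem:reg}(b), \eqref{taylor} and (w1),
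\begin{equation}\label{sigma}
\|\sigma(\ep k)\|_2\le C,\qquad\Big\|\frac{\sigma(\ep k)-\sigma(0)}{k+i}\Big\|_2\le C\ep .
\end{equation}

\smallskip\noindent\emph{First step: the two terms with $l+m=1$.} Since $\int\varphi_\kappa=0$, formula \eqref{phi} gives
\[
\phi(x)=\int_0^1\!\!\int\frac{y\cdot x'}{4\pi|x'|^3}(1-ik|x'|)\,e^{ik(|x'|+\ep t)}\,\varphi(dt,dy)\,d\theta,\qquad x'=x-\theta\ep y,
\]
where $\varphi(dt,dy)$ is the measure of Lemma \ref{lem:reg}(b). At $\ep=0$ this is $p_0\phi_*/(4\pi)$. For $r\ge1$ we can therefore write
\begin{equation}\label{psi}
\phi(x)=r^{-1}e^{ik(r-1)}\big(r^{-1}\psi_0+k\psi_1\big).
\end{equation}
Here $\psi_j$ is the integral against $\varphi(dt,dy)\,d\theta$ of $A_je^{ik\tau}$, with
\[
A_0=\frac{r^2\,y\cdot x'}{4\pi|x'|^3},\qquad A_1=\frac{-ir\,y\cdot x'}{4\pi|x'|^2},\qquad\tau=|x'|-r+1+\ep t .
\]
The $A_j$ are bounded and differ by $O(\ep)$ from their values at $\ep=0$. Also $\tau\ge0$ and $|\tau-1|\le\ep(1+t)$. Thus, uniformly in $x$,
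\begin{equation}\label{psi2}
\|\psi_j\|_2\le C,\qquad\Big\|\frac{\psi_j-\psi_j|_{\ep=0}}{k+i}\Big\|_2\le C\ep .
\end{equation}
By \eqref{Y}, for $j=0,1,2$ and $g\in\cA_2$,
\[
\|k^jr^{j-2}e^{2ik(r-1)}g\|_\cY\le Cw(2r)\|g\|_2 .
\]
Together with \eqref{sigma}--\eqref{psi2}, this shows that
\[
c_0^{-1}\sigma(\ep k)(\phi,bY\phi)=Lb+(k+i)e_1,\qquad\|e_1\|_\cY\le C\ep\|b\|_\cX,
\]
with $e_1$ linear in $b$.

On the support of $v_\mu$, which is compact, we have $\|G_k(x-x')\|_2\le C/|x-x'|$ and $\|\cG(x,x')-G_k(x-x')\|_2\le C\ep$. The same argument then gives
\[
c_0^{-1}\sigma(\ep k)(\phi,v_\mu\cG v_\mu\phi)=\cQ_\mu+(k+i)e_2,
\]
where $e_2$ is quadratic in $\mu$ and $\|e_2\|_\cY\le C\ep|\mu|^2$.

\smallskip\noindent\emph{Second step: a multilinear estimate.} Let each of $f_1,\dots,f_n$ be of the form $b(r)Y(\omega)$ or $v_\mu$, and put $f_i^*(r)=\sup_\omega|f_i(r\omega)|$. We claim that
\begin{equation}\label{multi}
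\|(\phi,f_1\cG f_2\cdots\cG f_n\phi)\|_\cY\le C^n\ep^{-2}\prod_i\|f_i^*\|_\cX .
\end{equation}
Insert \eqref{phi} and \eqref{G}, choose one of the two terms in each $\cG$, and fix the variables $t,y,y'$ of the measures in Lemma \ref{lem:reg}(b). Apart from a factor at most $\ep^{-2}$, we are left with the integral over $x_1,\dots,x_n$ of
\[
e^{iks_0}\prod_if_i(x_i)\prod_{\text{edges}}G_k(\text{edge}).
\]
Here $s_0$ is $\ep$ times the sum of the $t$ variables. An edge joins two consecutive points $x_i$, or joins some $x_i$ to a point of $\ep B$. Each $x_i$ lies on exactly two edges.

Split the integral according to the index $j$ for which $r_j=|x_j|$ is largest. This condition involves only the radii. Let $P,P'$ be the other ends of the two edges at $x_j$. Let $s_1$ be $s_0$ plus the total length of the remaining edges. Then
\[
\lambda=s_1+|P|+|P'|\le s_0+n+2\sum_{i\ne j}r_i .
\]
Apply Lemma \ref{lem:ang} to the integral in $\omega_j$. If $f_j=v_\mu$, then $r_j$ is bounded, and the same bound follows directly from \eqref{Y}. By (w1) and repeated use of (w2),
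\[
(1+\lambda)^2w(2r_j+\lambda)\le C^nw_2(s_0)\,w(2r_j)\prod_{i\ne j}\frac{w(2r_i)}{r_i}.
\]
By \eqref{elem}, the product of the inverse lengths of all edges is at most
\[
C^n\big(r_1|x_1-x_2|\cdots|x_{n-1}-x_n|r_n\big)^{-1}.
\]
By \eqref{newton}, the integral of this over all the angles is at most
\[
\frac{C^n}{r_1r_n}\prod_{i<n}\frac1{\max(r_i,r_{i+1})}\le\frac{C^n}{r_j^2}\prod_{i\ne j}\frac1{r_i}.
\]
Multiplying by the volume element $\prod r_i^2\,dr_i$ and integrating, we get $C^nw_2(s_0)\prod\|f_i^*\|_\cX$. Finally $w_2(s_0)\le\prod Ce^{\gamma t}$, which is integrable against the measures of Lemma \ref{lem:reg}(b). Summing over $j$ and over the $2^{n-1}$ choices proves \eqref{multi}.

\smallskip\noindent\emph{Third step.} By \eqref{multi}, the sum of the terms with $l+m\ge2$ has norm and Lipschitz constant in $\cY$ at most
\[
\ep^{-2}\sum_{n'\ge2}C_M^{n'}|h|^{n'-1}.
\]
This is $O(\ep)$, because $N\ge6$ gives $h=O(\ep^3)$. Multiplication by $1/(k+i)$ is bounded on $\cY$, and the proof is complete.
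\end{proof}

\section{Prescribing the determinant}\label{sec:inv}

The operator $L$ can be inverted under two linear constraints.

\begin{lem}\label{lem:L}
There is a linear map $\Lambda:\cJ_0\cap\cY\to\cX$ with $\|\Lambda g\|_\cX\le C\|g\|_\cY$ and with the following property. If $\pi g=0$, then $b=\Lambda g$ satisfies $Lb=g$, and its extension by zero is smooth on $(0,\infty)$. All derivatives of $b$ decay faster than any power. If $w=e^{c't^\alpha}$, they are $O(e^{-cr^\alpha})$ for every $c<2^\alpha c'$.
\end{lem}

\begin{proof}
Write $g=\int_1^\infty m(r)e^{2ikr}dr$, and put $m_2(r)=\int_r^\infty(r'-r)m(r')\,dr'$. By \eqref{taylor},
\[
g=g(0)+g'(0)k-4k^2\int_0^\infty m_2(r)e^{2ikr}dr .
\]
Hence $\|m_2\|_\cX\le C\|g\|_\cY$. Define
\[
b(r)=\frac43\int_r^\infty\big(r'^4r^{-3}-r'\big)m(r')\,dr'=4m_2(r)+\frac{16}{r^3}\int_r^\infty r'^2m_2(r')\,dr'.
\]
By (w3), $\int_1^{r'}r^{-3}w(2r)\,dr\le Cr'^{-2}w(2r')$. So the second expression gives the bound in $\cX$. The first expression gives the decay, since all derivatives of $m$ are $O(1/w(2r))$. It also shows that $\frac14b''+b'/r=m$.

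The condition $\pi g=0$ means that $\int rm\,dr=\int r^4m\,dr=0$. In that case the first expression vanishes for $r\le1$, and integration by parts gives
\[
Lb=\int\Big(\frac b{r^2}+\Big(\frac br\Big)'+\frac{b''}4\Big)e^{2ikr}dr=\int\Big(\frac{b'}r+\frac{b''}4\Big)e^{2ikr}dr=g.\qedhere
\]
\end{proof}

The quadratic term takes care of these two constraints.

\begin{lem}\label{lem:quad}
We have $\cQ_\mu\in\cJ_2$. The functions $\varrho_1,\varrho_2$ can be chosen so that $\pi\cQ_\mu=0$ only for $\mu=0$.
\end{lem}

\begin{proof}
Put $d=|x-x'|$. The function $r+r'+d$ is homogeneous of degree one on $\R^6$. In the corresponding polar coordinates, the image under it of a measure $\Phi(x,x')d^{-1}dx\,dx'$, with $\Phi\in C_c^\infty(\{r,r'>1\})$, has a smooth density with compact support in $(2,\infty)$. So $\cQ_\mu\in\cJ_2$.

Using $(1-it)e^{it}=1+t^2/2+it^3/3-t^4/8+\cdots$ we find
\[
\cQ_\mu'(0)=\frac i{4\pi}\Big(\int\varrho_\mu\Big)^2,\qquad\cQ_\mu^{(4)}(0)=\frac6\pi\iint\varrho_\mu(x)\varrho_\mu(x')\,\Pi_4(x,x')\,dx\,dx',
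\]
where $\Pi_4$ is the continuous function
\[
\Pi_4=\frac{d^3}{24}-\frac{d(r^2+r'^2)}4-\frac{r^3+r'^3}3-\frac{(r^2-r'^2)^2}{8d}.
\]
Take any $\varrho_1$ with $\int\varrho_1\ne0$. Consider the measure with mass $1$ at the points $(\pm2,0,0)$ and mass $-1$ at the points $(0,\pm2,0)$. It has total mass zero, and the double integral of $\Pi_4$ against it is $(80\sqrt2-64)/3\ne0$. Let $\varrho_2$ be a sufficiently fine even mollification of this measure. Then $\cQ_\mu'(0)=0$ forces $\mu_1=0$, after which $\cQ_\mu^{(4)}(0)=0$ forces $\mu_2=0$.
\end{proof}

We need to prescribe the determinant only up to an invertible factor. The next lemma uses this freedom to smooth the error term.

\begin{lem}\label{lem:unit}
If $F=1+\widehat f$ satisfies \eqref{weight}, there is an invertible $U_F\in\cA_2$ such that $\chi_F=1-FU_F$ belongs to $\cJ_2$.
\end{lem}

\begin{proof}
Choose $f_0\in C_c^\infty(0,\infty)$ with $\|\widehat f-\widehat f_0\|_2<1$. Then $U_1=(1+\widehat f-\widehat f_0)^{-1}$ is invertible in $\cA_2$, and $FU_1=1+X$ with $X=\widehat f_0U_1$. The function $X$ is the transform of a smooth function supported in some $[t_0,\infty)$, $t_0>0$, with all derivatives in $L^1(w_2\,dt)$. Take $n\ge2/t_0$ and
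\[
U_F=U_1\exp\Big(\sum_{j=1}^n\frac{(-X)^j}j\Big).
\]
Then $1-FU_F$ is $X^{n+1}$ times an entire function of $X$, so it lies in $\cJ_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Choose a weight satisfying \eqref{weight}. If $e^{ct^\alpha}f$ is integrable, take $w=e^{c't^\alpha}$ with $2^{-\alpha}c<c'<c$.

\smallskip\noindent\emph{First step: the equation.} Apply Lemma \ref{lem:unit} to $F$ and to $F_0=k^N/(k+i)^N$, and put $U_0=U_F/U_{F_0}$. Then
\begin{equation}\label{g0}
(k+i)^NFU_0=k^N+g_0,\qquad g_0=(k+i)^N\,\frac{\chi_{F_0}-\chi_F}{U_{F_0}}\in\cJ_2 .
\end{equation}
With $e$ as in Proposition \ref{prop:exp}, define
\[
g(b,\mu)=g_0+\cQ_\mu-(k+i)\chi_F\,e(b,\mu)\in\cJ_0\cap\cY .
\]
We shall solve $Lb=g(b,\mu)$.

Choose $g_1,g_2\in\cJ_2$ with $\pi g_1=(1,0)$ and $\pi g_2=(0,1)$, and put $\Pi g=g-g'(0)g_1-g^{(4)}(0)g_2$. By Lemma \ref{lem:quad} there is $M_1$ such that $|\pi\cQ_\mu|\ge|\pi g_0|+1$ for $|\mu|=M_1$. Take $M\ge M_1$ such that $\|\Lambda\Pi(g_0+\cQ_\mu)\|_\cX\le M-1$ for $|\mu|\le M_1$.

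By Proposition \ref{prop:exp} and \eqref{Y}, for small $\ep$ the map $b\mapsto\Lambda\Pi g(b,\mu)$ is a contraction of the ball $\|b\|_\cX\le M$. Its fixed point $b(\mu)$ depends continuously on $\mu$, and
\[
\pi g(b(\mu),\mu)=\pi\cQ_\mu+\pi g_0+O(\ep).
\]
On the sphere $|\mu|=M_1$ this map is homotopic to $\mu\mapsto\pi\cQ_\mu$ through maps without zeros. The latter is a homogeneous quadratic map of $\C^2$ with an isolated zero, so it has degree four. Hence $\pi g(b(\mu),\mu)=0$ for some $|\mu|<M_1$. For this $\mu$ and $b=b(\mu)$, Lemma \ref{lem:L} gives $Lb=g(b,\mu)$. It also shows that
\[
V=W_\ep+h\,b(r)Y(\omega)+h^{1/2}v_\mu
\]
is a Schwartz function with the asserted decay.

\smallskip\noindent\emph{Second step: proof of (a) and (b).} By Proposition \ref{prop:exp} and \eqref{g0},
\[
\cE=k^N+g_0+(k+i)(1-\chi_F)e=F\cdot\big((k+i)^NU_0+(k+i)U_Fe\big).
\]
On $\Cb$, $|U_0|$ is bounded below, while $|(k+i)U_Fe|\le C\ep|k+i|^3$. So the second factor has no zero when $\ep$ is small. For small $\ep$, Lemma \ref{lem:scalar} applies. It gives (a), since $D_V$ and $F$ both tend to $1$, and it gives the bound on the kernel.

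The upper bound in (b) is \eqref{carleman}. Since $Z(V)$ is compact, it suffices to prove the lower bound near each $k_0\in Z(V)$. The kernel at $k_0$ has dimension one. So there are $f_1,f_2$ such that $A(k)=I+K(k)+f_1\otimes f_2$ is invertible near $k_0$. Put $d(k)=1-(f_2,A(k)^{-1}f_1)$. Then $|d|\asymp|D_V|$ by \eqref{rankone}, and $(I+K)A^{-1}f_1=d\,f_1$. Hence $\|(I+K)^{-1}\|\ge c/|D_V|$ near $k_0$, and (b) follows from \eqref{carleman}.

\smallskip\noindent\emph{Third step: the converse.} Let $V\in\cS(\R^3)$ and $j\ge0$. If $s$ is large, the derivatives of $K$ of order at most $j$ are continuous and bounded on $\R$ in the Hilbert--Schmidt norm. They are $O(|k|^{-1})$ in operator norm \cite[Theorem 8.1]{JK}. For large real $k$,
\[
\log D_V=\sum_{n\ge2}\frac{(-1)^{n-1}}n\tr K^n .
\]
The $j$-th derivative of the sum over $n\ge3$ is $O(|k|^{-1})$. The same is true of
\[
\tr K^2=\frac1{(4\pi)^2}\int_0^\infty e^{2ikr}\int_{\Sp}\!\int V(x)V(x+r\omega)\,dx\,d\omega\,dr,
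\]
by an integration by parts in $r$. So $D_V\in\cF$ by \eqref{PW}.
\end{proof}

\section{Eigenvalues and real resonances}\label{sec:spec}

The function theory in this section is classical. It is the description, due to Carleson \cite{Ca} and to Taylor and Williams \cite{TW}, of the zero sets of analytic functions with smooth boundary values. We include the argument in the form we need.

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Clearly (ii) implies (i). Assume (i). Since $D_V$ is continuous and tends to $1$, the set $Z=Z(V)$ is compact. Since $D_V$ is bounded and not identically zero, its zeros satisfy the Blaschke condition, and $\log|D_V|$ is locally integrable on $\R$. H\"older continuity gives $|D_V(t)|\le C\dist(t,Z)^\theta$ for some $\theta>0$. So (iii) holds.

Assume (iii). By Theorem \ref{thm:det}, it suffices to find $F\in\cF$ with exactly the prescribed zeros. Let
\[
\mathcal B(k)=\prod_j\frac{k-k_j}{k-\bar k_j}.
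\]
If $E=\emptyset$, the product is finite and we take $F=\mathcal B$. Otherwise put $d(t)=\dist(t,Z)$. By \eqref{adm}, $E$ has measure zero. Let $\wt d\asymp d$ be a regularized distance \cite[Chapter VI]{St}. It is smooth on $\R\setminus E$, with $|\wt d^{(m)}|\le C_md^{1-m}$.

Let $l\ge0$ be smooth on $(0,\infty)$, with $l(y)=\log(1/y)$ for $y\le1/2$ and $l(y)=0$ for $y\ge1$. By \eqref{adm} there are $0<\delta_n\le2^{-n}$ with $\int l(\wt d/\delta_n)\,dt\le2^{-n}$. The function $\psi=\sum_nl(\wt d/\delta_n)$ is integrable, compactly supported and smooth off $E$. Moreover $\psi/\log(1/d)\to\infty$ as $d\to0$. At each point only $O(1+|\log d|)$ terms are nonzero, so $|\psi^{(m)}|\le C_md^{-m-1}$. Put
\[
F(k)=\mathcal B(k)\exp\Big(\frac i\pi\int\frac{\psi(t)}{t-k}\,dt\Big).
\]
This function is bounded and holomorphic on $\C_+$, where its zeros are the $k_j$. It is holomorphic at infinity, with value $1$, and $|F|=e^{-\psi}$ on $\R\setminus E$.

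On $\R\setminus E$, near $E$, every derivative of $\mathcal B$ is bounded by a power of $1/d$. The same holds for the Cauchy integral, as one sees by splitting it at distance $d/2$ from the point considered. Since $e^{-\psi}=O(d^n)$ for all $n$, the boundary function extends by zero on $E$ to a smooth function on $\R$. As $F$ is its Poisson integral, $F$ is continuous on $\Cb$. By \eqref{PW}, $F\in\cF$.
\end{proof}

For $0<\beta<1$ we shall use the function $\Phi_\beta(u)=(1+1/u)^\beta$, with the principal branch. Note that $|\arg(1+1/u)|\le|\arg u|$. Hence $\Re\Phi_\beta\ge c|u|^{-\beta}$ on any sector $|\arg u|\le\theta$ with $\theta<\min(\pi,\pi/(2\beta))$.

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Take $k_j=i|\lambda_j|^{1/2}$, with $E=\{0\}$ if the sequence is infinite and $E=\emptyset$ otherwise. Then $\dist(t,Z)\ge|t|$, so admissibility reduces to $\sum|\lambda_j|^{1/2}<\infty$.

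(b) Choose $\beta<1$ with $\beta/(1+\beta)>\alpha$. With $u=-ik$, put
\[
F=\exp(1-\Phi_\beta(u))\cos(\Phi_{\beta/2}(u)-1).
\]
Its zeros in $\C_+$ form an infinite sequence on the imaginary axis, tending to $0$. It is holomorphic at infinity, with value $1$. For some $\theta>\pi/2$ it is holomorphic and $O(e^{-c|u|^{-\beta}})$ on $|\arg u|\le\theta$. So $F=1+\widehat f\in\cF$ by \eqref{PW}. Moving the contour of the inverse Laplace transform to the rays $\arg u=\pm\theta$ gives, for $t\ge1$,
\[
|f(t)|\le C\int_0^\infty e^{-c(ty+y^{-\beta})}dy\le C\exp\big(-c't^{\beta/(1+\beta)}\big).
\]
Thus $e^{t^\alpha}f$ is integrable, and Theorem \ref{thm:det} applies.

(c) Apply Theorem \ref{thm:det} to $F=(k-k_0)^n/(k+i)^n$.
\end{proof}

\section{Large-time growth of the group $e^{-itH}$}\label{sec:time}

For $y\ge0$ put $\Gamma_\pm(y)=\sup\{|D_V(k)|^{-1}:k\in\C_+,\ \pm\Im k^2>y\}$. The next lemma is an application of Kato's theory of smooth perturbations \cite{Ka}.

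\begin{lem}\label{lem:group}
If $V$ satisfies \eqref{decay}, then $\|e^{-itH}\|\le Ce^{y|t|}\,\Gamma_\pm(y)$ for $\pm t\ge0$ and $y\ge0$.
\end{lem}

\begin{proof}
We treat $t\ge0$ and assume $\Gamma_+(y)<\infty$. Since $\|R_0(k)\|_{(s)}$ is bounded, \cite{Ka} gives
\begin{equation}\label{kato}
\int_\R\|\jx^{-s}e^{it\Delta}f\|^2dt\le C\|f\|^2 .
\end{equation}
So $z\mapsto\jx^{-s}(-\Delta-z)^{-1}f$ belongs to the $L^2$-valued Hardy space of $\C_+$, with norm at most $C\|f\|$. By $R=(I+K)^{-1}R_0$ and \eqref{carleman}, the function $\jx^{-s}(H-z)^{-1}f$ belongs to the Hardy space of $\{\Im z>y\}$, with norm at most $C\Gamma_+(y)\|f\|$. For large $\Im z$ it is the Laplace transform of $i\jx^{-s}e^{-itH}f$. The Paley--Wiener theorem now gives
\[
\int_0^\infty e^{-2yt}\|\jx^{-s}e^{-itH}f\|^2dt\le C\,\Gamma_+(y)^2\|f\|^2 .
\]
Insert this bound and the dual of \eqref{kato} into Duhamel's formula
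\[
e^{-itH}f=e^{it\Delta}f-i\int_0^te^{i(t-t')\Delta}Ve^{-it'H}f\,dt'.
\]
As $|V|\le C\jx^{-2s}$ and $\Gamma_+(y)\ge1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
(a) If $C_0>\sup|D_V|$, then $\log(C_0/|D_V(\sqrt z)|)$ is a positive harmonic function on $\Im z>0$. By Harnack's inequality it is at most $C/\Im z$ on bounded sets, and it is bounded for large $|z|$. So $\Gamma_+(y)\le Ce^{C/y}$. Take $y=t^{-1/2}$ in Lemma \ref{lem:group}.

(b) Write $\alpha=\beta/(1+\beta)$ with $0<\beta\le1$, and put $u=-i(k-1)$. Define
\[
F=\exp(1-\Phi_\beta(u))\quad\text{if }\beta<1,\qquad F=\exp\big(1-\Phi_{1/2}(u)-1/u\big)\quad\text{if }\beta=1 .
\]
In both cases $F$ is bounded on $\C_+$ and holomorphic at infinity, with value $1$. It is smooth on $\R$, and its only zero in $\Cb$ is $k=1$. By \eqref{PW}, $F\in\cF$. Moreover
\begin{equation}\label{Fb}
|F(k)|^{-1}\le C\exp(C|k-1|^{-\beta}),\qquad|F(1+iy)|^{-1}\ge\exp(y^{-\beta}-1)\quad(y>0).
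\end{equation}
Let $V$ be given by Theorem \ref{thm:det}. Then $Z(V)=\{1\}$, so $\sigma(H)=[0,\infty)$.

By \eqref{Fb}, $\Gamma_+(y)\le C\exp(Cy^{-\beta})$ for $y\le1$. Lemma \ref{lem:group} with $y=t^{\alpha-1}$ gives
\begin{equation}\label{up}
\|e^{-itH}\|\le Ce^{At^\alpha},\qquad t\ge0,
\end{equation}
for some $A>0$.

For the lower bound, let $T$ be large and $y=AT^{\alpha-1}$. For $t\ge T$ we have $At^\alpha\le yt$. Since $\Im(1+iy)^2=2y$, Theorem \ref{thm:det}(b), \eqref{Fb} and \eqref{up} give
\[
c\,e^{y^{-\beta}}\le1+\int_0^\infty e^{-2yt}\|e^{-itH}\|_{(s)}\,dt\le1+T\sup_{0\le t\le T}\|e^{-itH}\|_{(s)}+\frac Cy .
\]
As $y^{-\beta}=A^{-\beta}T^\alpha$, this proves the lower bound for the weighted norms.

Finally, $|F|$ is bounded below on $\{k\in\Cb:\Re k\le0\}$, so $\Gamma_-(0)<\infty$. By Lemma \ref{lem:group} the group is bounded for negative times. Hence
\[
\|e^{-itH}\|_{(s)}\le\|e^{-itH}\|\le C\|e^{-iTH}\|,\qquad0\le t\le T,
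\]
and the lower bound for $\|e^{-iTH}\|$ follows.
\end{proof}

\begin{rem}
The potentials constructed here are not radial, and their imaginary parts change sign. We make no claim about the spectra that occur within the radial class or the dissipative class, or in other dimensions.
\end{rem}

\end{document}
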